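\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\numberwithin{equation}{section}

\title[Continuity for anisotropic degenerate diffusion]{The sharp dimension for continuity in anisotropic degenerate parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the continuity of bounded entropy solutions of $\partial_t u+\dv f(u)=\dv(a(u)\nabla u)$, where $a$ is a smooth nonnegative matrix. In at most five space dimensions, all solutions are continuous if and only if $a$ has no fixed null vector on an interval, and they are H\"older continuous under the usual nondegeneracy condition of velocity averaging. The matrix may be singular at every value of $u$. Both conclusions fail from dimension six on, as an explicit example shows.
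\end{abstract}


\maketitle

\section{Introduction}\label{intro}

A fluid filtering through a layered or fibrous medium spreads at a rate that depends both on its concentration and on the direction. At certain concentrations the diffusion may switch off in some directions and remain active in others. The standard model for such processes is the equation
\begin{equation}\label{E}
\partial_t u+\dv f(u)=\dv\big(a(u)\nabla u\big) \quad \text{in } \Omega\subset\R^n\times\R,
\end{equation}
where $a(v)$ is a symmetric nonnegative matrix. It includes scalar conservation laws, so its solutions may have shocks. A planar shock with normal $\xi$ requires $a(v)\xi=0$ for all $v$ between its two states, and is therefore excluded by the condition
\begin{equation}\label{N}
\text{there is no $\xi\neq0$ such that $a(\cdot)\,\xi$ vanishes on an interval.}
\end{equation}
The quantitative form of \eqref{N} used in the theory of velocity averaging is
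\begin{equation}\label{T}
\sup_{|\xi|=1}\big|\{v : \xi\cdot a(v)\xi\le\delta\}\big|\le C\delta^{\alpha} \quad\text{for all }\delta>0,
\end{equation}
for some $\alpha>0$. The basic regularity question is whether these conditions make bounded solutions continuous.

We show that the answer depends on the dimension. Our main result is that, for smooth $a$ and
$$
n\le 5,
$$
condition \eqref{N} is necessary and sufficient for the continuity of all bounded entropy solutions of \eqref{E}, and that \eqref{T} makes them locally H\"older continuous (Corollary \ref{iff} and Theorem \ref{holder}). No assumption is made on the rank of $a$. For instance, the result covers the rank-one matrix $a(v)=s(v)\otimes s(v)$, with $s(v)=(1,v,\dots,v^{n-1})$, for which the equation is nowhere uniformly parabolic. The bound on $n$ is optimal. In $\R^3\times\R^3$, the discontinuous function
\begin{equation}\label{example}
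u(x,y)=\frac{|y|}{|x|+|y|}
\quad\text{solves}\quad
\dv_x\big((1-u)^3\nabla_xu\big)+\dv_y\big(u^3\nabla_yu\big)=0,
\end{equation}
although \eqref{T} holds (Theorem \ref{counter}). In this example the kernel of $a(v)$ has dimension three at two values of $v$. If its dimension exceeds two at no more than one value, we obtain continuity for every $n$. Our continuity theorem also applies to merely continuous $a$, under a slightly stronger form of \eqref{N}. The moduli of continuity are uniform, but they come from compactness and are not explicit.

The main obstacle is that the eigenvalues of $a$ are not comparable, so positivity need not spread in every direction. We prove that, for entire stationary supersolutions, a minimum always propagates along at least $\min\{3,n\}$ independent directions. The reason is that a nontrivial nonnegative supersolution cannot be supported in a tube around a plane. Maxima behave in the same way, and two three-dimensional subspaces of $\R^5$ share a line. An induction built on this fact gives a Liouville theorem, from which the regularity follows.

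For isotropic diffusion, continuity is a classical subject. The porous medium equation was treated by Caffarelli and Friedman \cite{CF}, general equations with one singular value in \cite{CE,D1,Sa,Z}, and equations with many singular values by DiBenedetto and Vespri \cite{DV}. For the anisotropic porous medium equation $\partial_tu=\sum_i\partial_{ii}u^{m_i}$, which is diagonal and degenerates only at $u=0$, continuity was studied by Henriques \cite{H}; see also \cite{FVV}. The well-posedness of \eqref{E} in the class of entropy solutions is due to Chen and Perthame \cite{CP}, after work of Kruzhkov \cite{K} and Carrillo \cite{Car}. Its regularity has been approached through the kinetic formulation. Lions, Perthame and Tadmor \cite{LPT} obtained compactness, and Tadmor and Tao \cite{TT} proved fractional Sobolev regularity under \eqref{T}. Their estimates were refined and extended in \cite{EKM,EM,Ge,GH}. As noted in \cite[Section 4.1]{TT}, these arguments do not give continuity. To our knowledge, the continuity of solutions under \eqref{T} has remained open even for $n=2$.

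Section \ref{notation} contains the hypotheses and the notion of solution. In Section \ref{minima}, we show by multiplying the variables that the minimum of finitely many solutions is a supersolution. Section \ref{compactness} provides compactness and a De Giorgi lemma, both valid in every dimension. The propagation of extreme values is the subject of Section \ref{propagation}, and it leads to the Liouville theorem in Section \ref{liouvillesec}. We prove the continuity and H\"older estimates in Section \ref{regularity} and verify \eqref{example} in Section \ref{sharpness}.

\section{Notation, hypotheses and entropy solutions}\label{notation}

Solutions take values in a fixed compact interval $J$, and all intervals are understood to have positive length. Points of $\R^{n+1}$ are written $z=(x,t)$, and
$$
Q_r(z_0):=B_r(x_0)\times(t_0-r^2,t_0+r^2), \qquad Q_r:=Q_r(0).
$$
For matrices, $M:N=\tr(M^TN)$ and $|M|^2=M:M$. For a matrix field $B$, we set $(\dv B)_l=\sum_i\partial_iB_{il}$ and $D^2:B=\sum_{i,j}\partial_{ij}B_{ij}$. Oscillations are essential oscillations. The semicontinuous envelopes of a bounded measurable function are
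$$
w_*(z):=\lim_{r\to0}\essinf_{Q_r(z)}w \qquad\text{and}\qquad w^*(z):=\lim_{r\to0}\esssup_{Q_r(z)}w,
$$
and they satisfy $w_*\le w\le w^*$ almost everywhere.

Let $A$ be a primitive of $a$, and put
$$
\mathcal Lw:=\partial_tw+\dv f(w)-D^2:A(w), \qquad M_I:=\frac1{|I|}\int_Ia(v)\,dv.
$$
Condition \eqref{N} says that $M_I$ is positive definite for every interval $I\subset J$. We call an interval $I_0\subset J$ \textit{regular}, with constants $c,\beta>0$, if
$$
M_I\ge c\,|I|^\beta\,\Id \quad\text{for every interval } I\subset I_0 .
$$
We shall use the following hypotheses, the first of which is in force throughout.

\begin{description}
\item[A1] $f\in C^1(J;\R^n)$, and $a$ is a continuous function on $J$ with values in the symmetric nonnegative $n\times n$ matrices.

\medskip

\item[A2] Every interval in $J$ contains a regular interval.

\medskip

\item[A3] Either $n\le5$, or $\dim\ker a(v)\ge3$ for at most one $v\in J$.
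\end{description}

\smallskip

Clearly {\bf (A2)} implies \eqref{N}. For the converse we need an elementary fact. If $g$ is a scalar or vector function of class $C^\ell$ on a compact interval $I_0$, then
\begin{equation}\label{taylor}
\max_{0\le i\le\ell}|g^{(i)}|\ge c_0>0 \ \text{ on } I_0
\quad\Longrightarrow\quad
\frac1{|I|}\int_I|g|\ge c\,|I|^\ell \ \text{ for all } I\subset I_0,
\end{equation}
where $c>0$ depends on $g$ only through $c_0$ and the modulus of continuity of $g^{(\ell)}$. Indeed, it suffices to consider short intervals $I=[v,v+d]$. On $[0,1]$, the function $s\mapsto g(v+ds)$ differs by $o(d^\ell)$ from its Taylor polynomial of degree $\ell$. This polynomial has a coefficient of size at least $c_0d^\ell/\ell!$, and all norms on polynomials of degree at most $\ell$ are equivalent.

\begin{lemma}\label{A2lemma}
If $a$ is of class $C^n$, or if $a$ is diagonal, then \eqref{N} implies {\bf (A2)}.
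\end{lemma}

\begin{proof}
In the diagonal case, each diagonal entry is positive on a dense open set, so $a$ is positive definite on a dense open set.

Let $a\in C^n$ and $N_j(v):=\bigcap_{i\le j}\ker a^{(i)}(v)$. The dimensions of these spaces are upper semicontinuous. Hence every interval contains a compact interval $I_0$ on which $N_0\supset\dots\supset N_n$ have constant dimension. Suppose $N_n\ne\{0\}$ on $I_0$. Then $N_j=N_{j+1}\neq\{0\}$ for some $j<n$. If $\xi(v)$ is a $C^1$ section of $N_j$, differentiation gives
$$
a^{(i)}\xi'=-a^{(i+1)}\xi=0,\qquad 0\le i\le j,
$$
so $\xi'\in N_j$. Thus $N_j$ does not depend on $v$, which contradicts \eqref{N}. Therefore $N_n=\{0\}$, and \eqref{taylor} applies to $g=a\xi$ with $\ell=n$, uniformly in $|\xi|=1$. Since $|a\xi|^2\le|a|\,\xi\cdot a\xi$, we obtain $M_I\ge c|I|^{2n}\Id$ for $I\subset I_0$.
\end{proof}

We use the local form of the definition in \cite{CP}; see also \cite{P}. Let $\sigma:=a^{1/2}$.

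\begin{definition}\label{def}
A measurable function $u:\Omega\to J$ is an entropy solution of \eqref{E} in the open set $\Omega$ if there is $G\in L^2_{loc}(\Omega;\R^n)$ such that, in the sense of distributions,
\begin{equation}\label{chain}
\dv\int^u\psi(v)\sigma(v)\,dv=\psi(u)\,G
\end{equation}
for every $\psi\in C(J)$, and
\begin{equation}\label{entropy}
\partial_t\eta(u)+\dv\int^u\eta'f'\,dv-D^2:\int^u\eta'a\,dv+\eta''(u)|G|^2\le0
\end{equation}
for every convex $\eta\in C^2(J)$.
\end{definition}

\begin{remark}\label{scaling}
By the monotone class theorem, \eqref{chain} extends to bounded Borel functions $\psi$. Any Borel square matrix with $\tilde\sigma\tilde\sigma^T=a$ has the form $\tilde\sigma=\sigma O$, with $O$ Borel and orthogonal, and using $\tilde\sigma$ in \eqref{chain} replaces $G$ by $O(u)^TG$. So the definition does not depend on the choice of the square root, and it is invariant under linear changes of variables. Specifically, if $L$ is symmetric and positive definite and $\rho,d>0$, then
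$$
\frac{u(x_0+\rho Lx,\,t_0+\rho^2t)-v_0}{d}
$$
is an entropy solution of the equation with coefficients
$$
\tilde a(s)=L^{-1}a(v_0+ds)L^{-1},\qquad \tilde f'(s)=\rho L^{-1}f'(v_0+ds).
$$
Likewise, $-u$ is an entropy solution for $a(-s)$ and $-f(-s)$. If $f=0$, the class of entropy solutions is also invariant under $x\mapsto-x$.
\end{remark}

\section{Minima of entropy solutions}\label{minima}

For two solutions, the next result is the Kato inequality of \cite{CP}, proved by Kruzhkov's doubling of variables \cite{K}. We need it for any finite number of solutions, so we give each solution its own variable.

\begin{proposition}\label{kato}
If $u_1,\dots,u_m$ are entropy solutions of \eqref{E} in $\Omega$, then
$$
\mathcal L\big(\max_iu_i\big)\le0\le\mathcal L\big(\min_iu_i\big)
$$
in the sense of distributions.
\end{proposition}

\begin{proof}
By Remark \ref{scaling}, it is enough to treat the maximum. Extend $a$ and $f'$ continuously to $\R$, by constants on each side of $J$. Let $H$ be the convolution of $r\mapsto\max r:=\max_ir_i$ with a standard mollifier supported in $[-\delta,\delta]^m$. Subscripts on $H$ denote derivatives. The function $H$ is convex and
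$$
|H-\max r|\le\delta,\qquad 0\le H_i\le1,\qquad |H_{ij}|\le C/\delta.
$$
Moreover, $H_i$ and $H_{ij}$ vanish where $r_i<\max r-2\delta$.

We first find functions $q_i$ and $P_{ij}$ on $J^m$ such that
$$
\partial_{r_i}q_i=H_if'(r_i),\qquad \partial_{r_i}P_{ii}=H_ia(r_i),\qquad
\partial_{r_i}\partial_{r_j}P_{ij}=H_{ij}\sigma(r_i)\sigma(r_j)\quad(i\ne j),
$$
and, uniformly as $\delta\to0$,
\begin{equation}\label{fluxes}
q_i\to f(\max r),\qquad P_{ij}\to A(\max r)\quad\text{for all } i,j.
\end{equation}
With all primitives taken from the left endpoint of $J$, set
$$
P_{ii}:=A(H)+\int H_i\,\big(a(r_i)-a(H)\big)\,dr_i,
$$
and define $q_i$ in the same way. The integrand tends to zero uniformly, because $|r_i-H|\le3\delta$ where $H_i\neq0$. For $i\ne j$, let $A_\delta$ be the mollification of $A$ at scale $\sqrt\delta$ and set
$$
P_{ij}:=A_\delta(H)+\iint\Big[H_{ij}\big(\sigma(r_i)\sigma(r_j)-A_\delta'(H)\big)-A_\delta''(H)H_iH_j\Big]dr_i\,dr_j .
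$$
This integrand is $o(1/\delta)$ and is supported in $\{|r_i-r_j|\le2\delta\}$, so \eqref{fluxes} holds.

Let $0\le\Phi\in C_c^\infty(\Omega^m)$. Below, $H$, $q_i$ and $P_{ij}$ are evaluated at $(u_1(z_1),\dots,u_m(z_m))$, and $G_i=G_i(z_i)$ is the field associated with $u_i$. We apply \eqref{entropy} to $u_i$ with the other variables frozen, and then integrate in those variables:
$$
\int H\,\partial_{t_i}\Phi+q_i\cdot\nabla_{x_i}\Phi+P_{ii}:D^2_{x_i}\Phi\ \ge\ \int H_{ii}|G_i|^2\,\Phi .
$$
For $i\ne j$, we use \eqref{chain} first in $z_i$ and then in $z_j$ to get
$$
\int P_{ij}:(\nabla_{x_i}\otimes\nabla_{x_j})\Phi=\int H_{ij}\,G_i\cdot G_j\,\Phi .
$$
The choice of the double primitive is irrelevant here, since terms independent of $r_i$ or of $r_j$ integrate to zero. We add all these relations. By convexity, the sum of the right-hand sides is nonnegative. Letting $\delta\to0$ and writing $U=\max_iu_i(z_i)$, $\bar\partial_t=\sum_i\partial_{t_i}$ and $\bar\nabla=\sum_i\nabla_{x_i}$, we obtain
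$$
\int U\,\bar\partial_t\Phi+f(U)\cdot\bar\nabla\Phi+A(U):(\bar\nabla\otimes\bar\nabla)\Phi\ge0 .
$$
Now take $\Phi=\varphi(z_1)\prod_{i\ge2}\phi_\varepsilon(z_i-z_1)$, where $0\le\varphi\in C_c^\infty(\Omega)$ and $\phi_\varepsilon$ is a mollifier. The operators $\bar\partial_t$ and $\bar\nabla$ act only on $\varphi$, and the result follows as $\varepsilon\to0$.
\end{proof}

\section{Compactness and semicontinuity}\label{compactness}

In this section, $\Lambda\ge1$ is a bound for $|J|$, $|a|$ and $|f'|$, and the dimension is arbitrary. Compactness under conditions such as \eqref{T} is a known consequence of velocity averaging \cite{EM,LPT,TT}. The combination of averaging with De Giorgi's iteration was used by Silvestre \cite{Si} for conservation laws. We derive the versions we need from one elementary decomposition.

\subsection{A decomposition of truncations}
Given an entropy solution $u$ and an interval $I=[k,k']\subset J$ with $M_I>0$, set
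$$
\theta_I:=\min\Big\{1,\frac{(u-k)_+}{|I|}\Big\},\qquad
K_{I,h}(x,t):=h^{-2}e^{-t/h^2}\,\Gamma_I(x,t)\,\chi_{\{t>0\}},
$$
where $\Gamma_I$ is the heat kernel of $P:=\partial_t-M_I:D^2$. Then $K_{I,h}$ is the fundamental solution of $1+h^2P$.

\begin{lemma}\label{decomposition}
Suppose $M_I\ge\lambda\,\Id$, with $0<\lambda\le1$. Let $\zeta\in C_c^\infty(\Omega;[0,1])$ and $Y\ge|\{u>k\}\cap\supp\zeta|$. For every $h\in(0,1]$ we can write $\zeta\theta_I=g_0+g_1+g_2$, where $g_0=K_{I,h}*(\zeta\theta_I)$ and
\begin{align*}
\|g_0\|_{L^\infty}&\le C\lambda^{-1/2}h^{-1}Y^{\frac1{n+2}},\\
\|g_1\|_{L^2}^2&\le n\,\big|\{k<u<k'\}\cap\supp\zeta\big|,\\
\|g_2\|_{L^1}&\le C\lambda^{-1/2}|I|^{-1}\|\zeta\|_{C^2}\,h\,Y.
\end{align*}
The constant $C$ depends only on $n$ and $\Lambda$.
\end{lemma}

\begin{proof}
Constants are entropy solutions. By Proposition \ref{kato}, $\mu_s:=-\mathcal L(\max\{u,s\})$ is a nonnegative measure for each $s\in J$. Testing with $\zeta$, after subtracting the constants $s$, $f(s)$ and $A(s)$, gives
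\begin{equation}\label{caccioppoli}
\int\zeta\,d\mu_s\le C\|\zeta\|_{C^2}Y\qquad\text{for } s\ge k.
\end{equation}
Write $\theta=\theta_I$, $M=M_I$ and $T=k+|I|\theta$, and put
$$
F:=\frac{f(T)-f(k)}{|I|},\qquad B:=\frac{A(T)-A(k)}{|I|},\qquad E:=B-\theta M.
$$
Then
$$
\partial_t\theta+\dv F-D^2:B=\frac{\mu_{k'}-\mu_k}{|I|}.
$$
The functions $\theta$, $F$ and $B$ are bounded by $\Lambda$ and vanish on $\{u\le k\}$. Since $0\le B\le M$, we have $-M\le E\le M$. Also, $E=0$ outside $\{k<u<k'\}$. Multiplying the equation by $\zeta$, we find
$$
P(\zeta\theta)=D^2:(\zeta E)+\dv X+\varrho,
$$
where
$$
X:=-\zeta F-2B\nabla\zeta,\qquad
\varrho:=\theta\,\partial_t\zeta+F\cdot\nabla\zeta+B:D^2\zeta+\zeta\,\frac{\mu_{k'}-\mu_k}{|I|}.
$$
By \eqref{caccioppoli}, the $L^1$ norm of $X$ and the total variation of $\varrho$ are at most $C|I|^{-1}\|\zeta\|_{C^2}Y$. With $K=K_{I,h}$, the decomposition holds for
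$$
g_1:=h^2K*D^2:(\zeta E),\qquad g_2:=h^2K*(\dv X+\varrho).
$$

When $M=\Id$ and $h=1$, we have $K\in L^{\frac{n+2}{n+1}}$ and $\nabla K\in L^1$. In general, scaling gives
$$
\|K\|_{L^1}=1,\qquad \|\nabla K\|_{L^1}+\|K\|_{L^{\frac{n+2}{n+1}}}\le C\lambda^{-1/2}h^{-1},
$$
and the bounds for $g_0$ and $g_2$ follow. Finally,
$$
|\widehat{g_1}(\xi,\tau)|=\frac{h^2\,|\xi\cdot\widehat{\zeta E}\,\xi|}{|1+h^2(i\tau+\xi\cdot M\xi)|}\le\big|M^{-1/2}\,\widehat{\zeta E}\,M^{-1/2}\big|.
$$
Since $|M^{-1/2}EM^{-1/2}|^2\le n$, Plancherel's theorem gives the bound for $g_1$.
\end{proof}

The point of the lemma is that the bound for $g_1$ does not involve $\lambda$.

\begin{proposition}\label{compact}
Let $(a_j,f_j)$ satisfy {\bf (A1)}, with $a_j\to a$ and $f_j'\to f'$ uniformly on $J$, and let $a$ satisfy \eqref{N}. Let $u_j$ be corresponding entropy solutions, whose domains contain any given compact subset of $\Omega$ for large $j$. Then a subsequence converges in $L^1_{loc}(\Omega)$ to an entropy solution of \eqref{E}.
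\end{proposition}

\begin{proof}
Fix $\zeta\in C_c^\infty(\Omega;[0,1])$ and split $J$ into $N$ equal intervals $I$. For large $j$, the averages of $a_j$ over these intervals are at least $\lambda_N\Id$, with $\lambda_N>0$. We apply Lemma \ref{decomposition} to each term in
$$
\zeta\,(u_j-\min J)=\frac{|J|}N\sum_I\zeta\,\theta_{I,j}.
$$
The sets that appear in the bounds for the terms $g_1$ are disjoint. By the Cauchy--Schwarz inequality, these terms contribute at most $C(\zeta)N^{-1/2}$ in $L^2$. The terms $g_2$ contribute at most $C(\zeta,N)\,h$ in $L^1$. For fixed $N$ and $h$, the terms $g_0$ are bounded and equicontinuous, because the kernels converge in $L^1$ as $j\to\infty$. Taking $N$ large and then $h$ small, we see that $(\zeta u_j)$ is totally bounded in $L^1$. Hence a subsequence converges to some $u$, in $L^1_{loc}$ and almost everywhere.

By \eqref{entropy} with $\eta(v)=v^2/2$, the fields $G_j$ are bounded in $L^2_{loc}$, so we may assume $G_j\rightharpoonup G$. Since $a_j^{1/2}\to a^{1/2}$ uniformly, \eqref{chain} passes to the limit. So does \eqref{entropy}, by the weak lower semicontinuity of the $L^2$ norm.
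\end{proof}

\subsection{From measure to pointwise information}

\begin{lemma}\label{degiorgi}
Let $[p,q]$ be a regular interval, with constants $c$ and $\beta$. There is $\nu>0$, depending only on $n$, $\Lambda$, $c$, $\beta$ and $q-p$, such that every entropy solution in $Q_1$ satisfies
$$
|\{u>p\}\cap Q_1|\le\nu\quad\Longrightarrow\quad u\le q\ \text{ a.e. in } Q_{1/2}.
$$
\end{lemma}

\begin{proof}
Set
$$
k_i:=q-2^{-i}(q-p),\qquad r_i:=\tfrac12(1+2^{-i}),\qquad Y_i:=|\{u>k_i\}\cap Q_{r_i}|.
$$
We may assume $0<Y_i\le1$ for all $i$. Split $[k_i,k_{i+1}]$ into $N$ equal intervals. One of them, $I=[k,k']$, satisfies $|\{k<u<k'\}\cap Q_{r_i}|\le Y_i/N$. Take a cutoff $\zeta$ supported in $Q_{r_i}$, equal to one on $Q_{r_{i+1}}$, with $\|\zeta\|_{C^2}\le C4^i$. We apply Lemma \ref{decomposition} with $Y=Y_i$, $\lambda=\min\{1,c|I|^\beta\}$ and $h=Y_i^{1/(2n+4)}$.

On $\{u>k_{i+1}\}\cap Q_{r_{i+1}}$ we have $\zeta\theta_I=1$. Integrating over this set, we get
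\begin{align*}
Y_{i+1}&\le Y_i\|g_0\|_{L^\infty}+Y_i^{1/2}\|g_1\|_{L^2}+\|g_2\|_{L^1}\\
&\le CY_i\Big((2^iN)^b\,Y_i^{\frac1{2n+4}}+N^{-1/2}\Big),
\end{align*}
where $b=3+\beta/2$. The choice $N=\lceil Y_i^{-\kappa}\rceil$, with $\kappa=1/(b(4n+8))$, yields
$$
Y_{i+1}\le C\,2^{bi}\,Y_i^{1+\kappa/2}.
$$
If $Y_0$ is small enough, induction gives $Y_i\le2^{-2bi/\kappa}Y_0\to0$.
\end{proof}

It is known that a lemma of this type implies semicontinuity (see, for example, \cite{L}). We need this principle for sequences of solutions.

\begin{corollary}\label{semicontinuity}
In the setting of Proposition \ref{compact}, suppose that every interval in $J$ contains an interval which is regular for all $a_j$, with constants independent of $j$. If $u_j\to u$ in $L^1_{loc}(\Omega)$ and $z_j\to z\in\Omega$, then
\begin{equation}\label{lsc}
u_*(z)\le\liminf_{j\to\infty}\,(u_j)_*(z_j),\qquad \limsup_{j\to\infty}\,u_j^*(z_j)\le u^*(z).
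\end{equation}
In particular, under {\bf (A2)}, every entropy solution satisfies $u_*=u^*$ a.e.
\end{corollary}

\begin{proof}
By symmetry it suffices to prove the second inequality, and we may assume $u^*(z)<\max J$. Take a common regular interval $[p,q]$ with $p>u^*(z)$ and $q$ as close to $u^*(z)$ as we wish. For a small $r\le1$, we have $\esssup_{Q_r(z)}u<p$, so $|\{u_j>p\}\cap Q_r(z)|\to0$. By Lemma \ref{degiorgi} and scaling, $u_j\le q$ a.e. in $Q_{r/2}(z)$ for large $j$. This proves \eqref{lsc}.

Almost every $z_0$ is a Lebesgue point of $u$ with respect to the cylinders $Q_r(z_0)$. At such a point, the solutions $u(x_0+rx,t_0+r^2t)$, whose flux is $rf$, converge to the constant $u(z_0)$ as $r\to0$. Applying \eqref{lsc} at the origin gives $u_*(z_0)=u^*(z_0)$.
\end{proof}

\section{Propagation of extreme values}\label{propagation}

Here we assume \eqref{N} and take $f=0$, $J=[0,1]$ and $A(0)=0$. Let $\K$ be the set of entropy solutions $u:\R^{n+1}\to[0,1]$, and let $\F$ be the set of infima of countable families in $\K$. By Proposition \ref{kato} and dominated convergence,
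\begin{equation}\label{super}
\partial_tw-D^2:A(w)\ge0\qquad\text{for every } w\in\F.
\end{equation}
The class $\F$ contains the constants in $[0,1]$. It is closed under countable infima, translations and the maps $w\mapsto w(sx,s^2t)$, $s\neq0$.

Given $w\in\F$ and $E\subset\R^{n+1}$, choose a countable dense set $D\subset E$ and define
$$
w^E:=\inf_{h\in D}w(\cdot+h)\in\F.
$$
Translations are continuous in $L^1_{loc}$, so $w^E\le w(\cdot+h)$ a.e. for every $h\in E$. In particular, if $E$ is a subspace, then $w^E$ is invariant under translations by $E$.

When $E$ is the open ball of radius $\delta$ about the origin, we write $w^\delta$. This is the inf-convolution familiar from free boundary problems \cite{Caf}. By Fubini's theorem, for almost every $z$, $w^\delta(z)$ is at most the essential infimum of $w$ on the ball of radius $\delta$ about $z$. Therefore
\begin{equation}\label{fat}
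w^\delta=0\quad\text{a.e. in the $\delta$-neighbourhood of }\{w_*=0\}.
\end{equation}
On the other hand, if $w_*(z)>0$, then $(w^\delta)_*(z)>0$ for small $\delta$.

\subsection{Propagation backwards in time}

\begin{lemma}\label{backward}
If $w\in\F$ and $w_*(x_0,t_0)=0$, then $w_*(x_0+e,t)=0$ for every $t<t_0$ and every $e$ in the range of $a(0)$.
\end{lemma}

\begin{proof}
Suppose $w_*(x_0+e,t)>0$. Replacing $w$ by $w^\delta$, we may assume that $w=0$ a.e. near $(x_0,t_0)$ and $w>0$ a.e. near $(x_0+e,t)$. We apply \eqref{super} to $\min\{w,k\}$, divide by $k$ and let $k\to0$. This shows that $\chi_{\{w>0\}}$ is a supersolution for the linear operator $\partial_t-a(0):D^2$. A fine mollification $\phi\ge0$ of this function is a smooth supersolution with bounded derivatives, and $\phi(x_0,t_0)=0$, $\phi(x_0+e,t)=1$. It follows that
$$
s\longmapsto\int_{\R^n}\phi\big(x_0+\sqrt{2(t_0-s)}\,\sigma(0)\xi,\ s\big)\,e^{-|\xi|^2/2}\,d\xi
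$$
is nondecreasing on $[t,t_0]$. It vanishes at $s=t_0$. But it is positive at $s=t$, since $e$ lies in the range of $\sigma(0)$. This is a contradiction.
\end{proof}

\subsection{Propagation in three directions}
Let $W$ be a subspace of $\R^n$, and put $\widehat W:=W\times\R$ and $V:=W^\perp$. Denote by $\F_W$ the set of elements of $\F$ that are invariant under translations by $\widehat W$. We regard them as functions on $V$. By \eqref{super}, they satisfy
\begin{equation}\label{stationary}
\int_VA(w):D^2\varphi\le0\qquad\text{for all } 0\le\varphi\in C_c^\infty(V).
\end{equation}
The set of directions along which zeros always propagate is
$$
S_0(W):=\big\{e\in V:\ w_*(e)=0\ \text{ for every } w\in\F_W \text{ with } w_*(0)=0\big\}.
$$
It is closed under addition, since $\F_W$ is invariant under translations. It is closed under multiplication by scalars, since $\F_W$ is invariant under $w\mapsto w(s\,\cdot)$. Thus $S_0(W)$ is a subspace. The following estimate is the heart of the proof.

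\begin{proposition}\label{three}
For every subspace $W$,
$$
\dim S_0(W)\ge\min\{3,\dim V\}\quad\text{and}\quad \dim S_0(W)\ge\dim V-\dim\ker a(0).
$$
\end{proposition}

\begin{proof}
By Lemma \ref{backward}, $S:=S_0(W)$ contains the orthogonal projection onto $V$ of the range of $a(0)$. This gives the second inequality.

Suppose the first one fails, so that $\dim S\le2$ and $V=S\oplus S'$ orthogonally, with $S'\ne\{0\}$. In this proof, we write the points of $V$ as $(x,y)\in S\times S'$.

We first construct a nontrivial element of $\F_W$ that vanishes near the boundary of the tube $Z:=\{|y|<1\}$. Let $e\in S'$ be a unit vector. Since $-e\notin S$, after a translation we find $w_e\in\F_W$ with
$$
(w_e)_*(e)=0<(w_e)_*(0).
$$
By the definition of $S$, $(w_e)_*$ vanishes on all of $e+S$. In view of \eqref{fat}, we may assume that $w_e=0$ a.e. in $\{|y-e|<\delta_e\}$ for some $\delta_e>0$, while still $(w_e)_*(0)>0$. Finitely many of the balls $\{|y-e|<\delta_e\}$ cover the unit sphere of $S'$. The minimum $w\in\F_W$ of the corresponding functions satisfies, for some $\delta>0$,
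\begin{equation}\label{tube}
w_*(0)>0\qquad\text{and}\qquad w=0\ \text{ a.e. in }\big\{\big||y|-1\big|<\delta\big\}.
\end{equation}

We now show that \eqref{tube} is impossible. Let $\tau(k)$ be the trace of the quadratic form $A(k)$ restricted to $S'$. By \eqref{N}, $\tau$ is strictly increasing, and $\tau(0)=0$. For $R\ge1$, let $\zeta(x)=\zeta_1(x/R)$, where $\zeta_1$ is a cutoff equal to one for $|x|\le1$ and supported in $|x|\le2$. If $S=\{0\}$, take $\zeta=1$. Let $\psi(y)$ be a cutoff equal to one for $|y|\le1$ and supported in $|y|<1+\delta$. We test \eqref{stationary} with $\varphi=\zeta(x)^2|y|^2\psi(y)$. By \eqref{tube}, only $Z$ contributes, and
$$
\int_Z 2\zeta^2\tau(w)+8\zeta\,A(w)\nabla\zeta\cdot y+|y|^2A(w):D^2(\zeta^2)\le0.
$$
Since $A(w)\ge0$ and $|y|<1$ in $Z$,
\begin{align*}
|8\zeta\,A(w)\nabla\zeta\cdot y|&\le\zeta^2A(w)y\cdot y+16A(w)\nabla\zeta\cdot\nabla\zeta\\
&\le\zeta^2\tau(w)+16A(w)\nabla\zeta\cdot\nabla\zeta.
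\end{align*}
Using $|A(w)|\le Cw$, we arrive at
\begin{equation}\label{capacity}
\int_Z\zeta^2\tau(w)\le\frac C{R^2}\int_{Z\cap\{|x|\le2R\}}w .
\end{equation}
Because $\dim S\le2$, the right-hand side is bounded as $R\to\infty$. Hence $\tau(w)\in L^1(Z)$, and $\{w>\varepsilon\}\cap Z$ has finite measure for every $\varepsilon>0$. The right-hand side of \eqref{capacity} is then at most
$$
C\varepsilon+CR^{-2}\,\big|\{w>\varepsilon\}\cap Z\big|.
$$
Letting $R\to\infty$ and then $\varepsilon\to0$, we conclude that $w=0$ a.e. in $Z$. This contradicts $w_*(0)>0$.
\end{proof}

All the results of this section apply to the functions $1-u$, $u\in\K$, which solve the equation with diffusion $a(1-v)$. We denote the corresponding subspace by $S_1(W)$. It obeys Proposition \ref{three} with $a(1)$ in place of $a(0)$.

\section{A Liouville theorem}\label{liouvillesec}

\begin{theorem}\label{liouville}
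Assume {\bf (A1)}--{\bf (A3)} and $f=0$. Then every entropy solution $u:\R^{n+1}\to J$ of \eqref{E} is constant.
\end{theorem}

\begin{proof}
Suppose that $u_0$ is a nonconstant solution. After an affine change of the unknown and a restriction of $J$, we may assume
$$
\essinf u_0=0,\qquad\esssup u_0=1,\qquad J=[0,1].
$$
We use the notation of Section \ref{propagation}. By Proposition \ref{compact}, $\K$ is compact in $L^1_{loc}$. By \eqref{lsc}, for any set $E\subset\R^{n+1}$, each of the conditions ``$u_*=0$ on $E$'' and ``$u^*=1$ on $E$'' defines a closed subset of $\K$.

For $u\in\K$, let $\mathcal H_W(u)\subset\K$ be the closure of $\{u(\cdot+h):h\in\widehat W\}$. We call a subspace $W\subset\R^n$ \textit{admissible} if it has the following properties.
\begin{enumerate}
\item[(a)] Some $u\in\K$ satisfies $u_*=0$ and $u^*=1$ on $\widehat W$.
\item[(b)] If $u\in\K$ and $u_*(0)=0$, then some $v\in\mathcal H_W(u)$ has $v_*=0$ on $\widehat W$.
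\item[(c)] If $u\in\K$ and $u^*(0)=1$, then some $v\in\mathcal H_W(u)$ has $v^*=1$ on $\widehat W$.
\end{enumerate}
We will show that $\R^n$ is admissible. This is a contradiction, since $u_*=u^*$ a.e. by Corollary \ref{semicontinuity}.

\smallskip

\textit{Step 1. The subspace $\{0\}$ is admissible.} If $u_*(0)=0$, then $u_*(0,t)=0$ for all $t\le0$, by Lemma \ref{backward}. So every limit point $v$ of the sequence $u(x,t-j)$ satisfies $v_*=0$ on $\{0\}\times\R$. This gives (b), and (c) is symmetric.

For (a), take points $z_j$ and $z_j'$ with $(u_0)_*(z_j)\to0$ and $u_0^*(z_j')\to1$. Choose $R_j$ so large that both points lie in $Q_{R_j/j}$. By \eqref{lsc}, a limit point $u$ of $u_0(R_jx,R_j^2t)$ satisfies $u_*(0)=0$ and $u^*(0)=1$. The same time translations now give (a).

\smallskip

\textit{Step 2. Minimal sets.} Let $W$ be admissible. As in topological dynamics, we call $\mathcal M\subset\K$ minimal if it is nonempty, closed and invariant under translations by $\widehat W$, and no proper subset has these properties. By compactness and Zorn's lemma, every nonempty closed invariant set contains a minimal one. We claim that, for a minimal set $\mathcal M$,
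\begin{equation}\label{claim}
\begin{gathered}
u_*=0\ \text{ on }\widehat W\ \text{ for all }u\in\mathcal M\\
\Longrightarrow\quad u_*=0\ \text{ on }(W+S_0(W))\times\R\ \text{ for all }u\in\mathcal M.
\end{gathered}
\end{equation}

Fix $e\in S_0(W)$ and $u\in\mathcal M$. The function $w=u^{\widehat W}$ belongs to $\F_W$, and $w\le u$. Thus $w_*(0)=0$, and hence $w_*(e)=0$. It follows that there are $z_j\to(e,0)$ and $h_j\in\widehat W$ with
$$
u_*(z_j+h_j)\to0.
$$
Indeed, otherwise $u\ge\varepsilon$ a.e. in the $\varepsilon$-neighbourhood of $(e,0)+\widehat W$ for some $\varepsilon>0$, which would give $w_*(e)\ge\varepsilon$.

By \eqref{lsc}, a limit point $v\in\mathcal M$ of $u(\cdot+h_j)$ satisfies $v_*(e,0)=0$. Property (b), applied to $v(\cdot+(e,0))$, provides an element of $\mathcal H_W(v)\subset\mathcal M$ whose lower envelope vanishes on $(e,0)+\widehat W$. The elements of $\mathcal M$ with this property form a closed invariant set, which by minimality is all of $\mathcal M$. This proves \eqref{claim}. Symmetrically, the same implication holds with $u^*=1$ and $S_1(W)$.

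\smallskip

\textit{Step 3. Enlarging the subspace.} Let $W\ne\R^n$ be admissible and put $d=n-\dim W$. If $d\le5$, Proposition \ref{three} gives
$$
\dim S_0(W)+\dim S_1(W)\ge2\min\{3,d\}>d.
$$
If $d\ge6$, then by {\bf (A3)} one of $a(0)$ and $a(1)$ has a kernel of dimension at most two, and the sum is at least $3+(d-2)>d$. In either case there is a nonzero vector $e\in S_0(W)\cap S_1(W)$.

We check that $W':=W+\R e$ is admissible. The functions in (a) form a nonempty closed invariant set. By Step 2, the elements of any minimal subset satisfy (a) for $W'$. Next, suppose $u_*(0)=0$. By (b), the elements $v\in\mathcal H_W(u)$ with $v_*=0$ on $\widehat W$ form a nonempty closed invariant set. By \eqref{claim}, the elements of any minimal subset have $v_*=0$ on $W'\times\R$. Since $\mathcal H_W(u)\subset\mathcal H_{W'}(u)$, we obtain (b) for $W'$. Property (c) follows in the same way.

After $n$ such steps we reach $\R^n$, and the proof is complete.
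\end{proof}

\section{Local continuity and H\"older estimates}\label{regularity}

\subsection{A uniform modulus of continuity}

\begin{theorem}\label{continuity}
Assume {\bf (A1)}--{\bf (A3)}. There is a nondecreasing function $\omega$, with $\omega(0^+)=0$ and depending only on $n$, $J$, $a$ and $f$, such that every entropy solution $u:\Omega\to J$ of \eqref{E} satisfies
$$
\osc_{Q_\rho(z)}u\le\omega\Big(\frac\rho r\Big)
$$
whenever $Q_r(z)\subset\Omega$ and $0<\rho\le r\le1$. In particular, $u$ has a continuous representative.
\end{theorem}

\begin{proof}
If not, there are $\varepsilon>0$, solutions $u_j$ in $Q_{r_j}$, with $r_j\le1$, and radii $\rho_j$, with $\rho_j/r_j\to0$, such that $\osc_{Q_{\rho_j}}u_j\ge\varepsilon$. The functions $w_j(x,t)=u_j(\rho_jx,\rho_j^2t)$ are entropy solutions in $Q_{r_j/\rho_j}$, with diffusion $a$ and flux $\rho_jf$. By Proposition \ref{compact} and Theorem \ref{liouville}, a subsequence converges in $L^1_{loc}(\R^{n+1})$ to a constant. By \eqref{lsc}, both $(w_j)_*$ and $w_j^*$ converge to this constant uniformly on $\overline{Q_1}$. This contradicts $\osc_{Q_1}w_j\ge\varepsilon$.
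\end{proof}

\begin{corollary}\label{iff}
Let $n\le5$, and let $a$ be of class $C^n$ or diagonal. All entropy solutions of \eqref{E} with values in $J$ are continuous if and only if \eqref{N} holds.
\end{corollary}

\begin{proof}
Sufficiency follows from Lemma \ref{A2lemma} and Theorem \ref{continuity}. Conversely, suppose $a\xi=0$ on a compact interval $I$, with $\xi\neq0$, and let $g=\xi\cdot f$. There is a subinterval on which the graph of $g$ lies on one side of its chord. Indeed, if $g$ is affine on $I$ we take $I$ itself, and otherwise we take a component of the set where $g$ differs from its chord over $I$. By Oleinik's condition, the endpoints of this subinterval, in the right order, are the states of an entropy-admissible jump $U(s,t)$ for $\partial_tU+\partial_sg(U)=0$. Then $U(\xi\cdot x,t)$ is a discontinuous entropy solution of \eqref{E}, with $G=0$.
\end{proof}

\subsection{H\"older continuity}
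We now assume that $n\le5$ and that $a\in C^\infty(J)$ satisfies \eqref{T}. Fix an integer $\ell\ge1/\alpha$. A zero of $\xi\cdot a\xi$ of order greater than $\ell$ would violate \eqref{T}. By compactness and \eqref{taylor}, it follows that
\begin{equation}\label{lower}
M_I\ge c\,|I|^\ell\,\Id\qquad\text{for every interval } I\subset J.
\end{equation}
We use intrinsic scaling in the sense of DiBenedetto \cite{D2}, with cylinders whose bases are the ellipsoids determined by $M_I$. For $I=[v,v+d]$, the normalised diffusion is
$$
a_I(s):=M_I^{-1/2}\,a(v+ds)\,M_I^{-1/2},\qquad s\in[0,1].
$$

\begin{lemma}\label{reduction}
There are $\varepsilon\in(0,1)$ and $R\ge1$ with the following property. If $|I|\le\varepsilon$ and $w:Q_R\to[0,1]$ is an entropy solution with diffusion $a_I$ and a flux $\tilde f$ such that $|\tilde f'|\le\varepsilon$, then $\osc_{Q_1}w\le1/2$.
\end{lemma}

\begin{proof}
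Suppose the statement fails for $\varepsilon=1/j$ and $R=j$, with intervals $I_j$ and solutions $w_j$. Write $a_j=a_{I_j}$. By \eqref{lower},
$$
|a_j^{(\ell+1)}|\le C|I_j|\to0,
$$
so $a_j$ differs from a polynomial of degree at most $\ell$ by $o(1)$ in $C^{\ell+1}$. Since $a_j\ge0$ and $\int_0^1a_j=\Id$, these polynomials are bounded in $L^1$, and hence in every norm. Along a subsequence, $a_j\to a_\infty$ in $C^{\ell+1}$, where $a_\infty\ge0$ is a polynomial of degree at most $\ell$ and $\int_0^1a_\infty=\Id$.

For each unit vector $\xi$, the polynomial $\xi\cdot a_\infty\xi$ is nonzero. By compactness, there is $c_0>0$ such that
$$
\max_{0\le i\le\ell}\big|\xi\cdot a_j^{(i)}(s)\xi\big|\ge c_0\qquad\text{for } s\in[0,1],\ |\xi|=1,
$$
for $j=\infty$ and for all large $j$. By \eqref{taylor}, $[0,1]$ is regular for all these matrices, with the same constants. Proposition \ref{compact} and Theorem \ref{liouville} show that a subsequence of $(w_j)$ converges to a constant. By \eqref{lsc}, $\osc_{Q_1}w_j\to0$ along this subsequence, a contradiction.
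\end{proof}

\begin{theorem}\label{holder}
Let $n\le5$, and let $a\in C^\infty(J)$ satisfy \eqref{T}. There are $\gamma\in(0,1)$ and $C>0$, depending only on $n$, $J$, $a$ and $f$, such that every entropy solution $u:\Omega\to J$ of \eqref{E} satisfies
$$
\osc_{Q_\rho(z)}u\le C\Big(\frac\rho r\Big)^\gamma
$$
whenever $Q_r(z)\subset\Omega$ and $0<\rho\le r\le1$.
\end{theorem}

\begin{proof}
We may take $z=0$. With $\varepsilon$ and $R$ from Lemma \ref{reduction}, and a small $\delta>0$ to be fixed, set
$$
d_j:=2^{-j}\min\{\varepsilon,|J|\},\qquad \kappa:=\min\Big\{\frac1{2R},2^{-\ell/2}\Big\},\qquad\rho_j:=\delta r\kappa^j.
$$
We construct nested closed intervals $I_j\subset J$, of length $d_j$, such that
\begin{equation}\label{induction}
u\in I_j\ \text{ a.e. in } T_j(Q_R)\subset Q_r,\quad\text{where } T_j(x,t):=\big(\rho_jM_{I_j}^{1/2}x,\ \rho_j^2t\big).
\end{equation}
The matrices $M_I$ are uniformly bounded, so Theorem \ref{continuity} gives \eqref{induction} for $j=0$ if $\delta$ is small.

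Assume \eqref{induction} holds for some $j$. By Remark \ref{scaling}, $(u\circ T_j-\min I_j)/d_j$ is an entropy solution in $Q_R$, with values in $[0,1]$ and diffusion $a_{I_j}$. By \eqref{lower}, its flux satisfies
$$
|\tilde f'|\le C\rho_j\,d_j^{-\ell/2}\le C\delta\,d_0^{-\ell/2}\le\varepsilon,
$$
once $\delta$ is small. By Lemma \ref{reduction}, the values of $u$ in $T_j(Q_1)$ lie in an interval $I_{j+1}\subset I_j$ of length $d_{j+1}$. Since $a\ge0$, we have $M_{I_{j+1}}\le2M_{I_j}$, and so
$$
M_{I_{j+1}}^{1/2}B_1\subset\sqrt2\,M_{I_j}^{1/2}B_1.
$$
As $\sqrt2\kappa R\le1$, this gives $T_{j+1}(Q_R)\subset T_j(Q_1)$, which closes the induction.

By \eqref{lower}, $T_j(Q_R)$ contains the cylinder $Q_s$ with $s=c\,r\,(2^{-\ell/2}\kappa)^j$, for a fixed $c>0$. The oscillation of $u$ on this cylinder is at most $2^{-j}$. The theorem follows, with $\gamma=\log2/\log(2^{\ell/2}/\kappa)$.
\end{proof}

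\section{A discontinuous solution in dimension six}\label{sharpness}

The dimension count in the proof of Theorem \ref{liouville} can fail once there is room for two three-dimensional subspaces that meet only at the origin. We now show that this configuration occurs. Like the unbounded minimisers of anisotropic functionals found by Giaquinta \cite{Gi} and Marcellini \cite{M}, the example sets two groups of variables against each other. Here the two degenerate values allow the solution to be bounded.

\begin{theorem}\label{counter}
Let $n\ge6$, $J=[0,1]$, $f=0$ and
$$
a(v)=\operatorname{diag}\big((1-v)^3\,\Id_3,\ v^3\,\Id_3,\ \Id_{n-6}\big).
$$
Then {\bf (A1)}, {\bf (A2)} and \eqref{T} hold, with $\alpha=1/3$. In the coordinates $(x,y,y')\in\R^3\times\R^3\times\R^{n-6}$, the function
$$
u=\frac{|y|}{|x|+|y|}
$$
is a stationary entropy solution of \eqref{E}. It belongs to $H^1_{loc}(\R^n)$ and has oscillation one in every neighbourhood of the origin.
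\end{theorem}

\begin{proof}
The assertions about $a$ follow from $a(v)\ge\min\{v,1-v\}^3\,\Id$. The variable $y'$ plays no role, so let $n=6$. Put $r=|x|$ and $s=|y|$. Since $|\nabla u|\le1/(r+s)$, we have $u\in H^1_{loc}$.

For radial functions in $\R^3$, $\Delta_y\phi=s^{-1}\partial_s^2(s\phi)$. Hence, for $r,s>0$,
$$
\Delta_yu^4=\frac1s\,\partial_s^2\frac{s^5}{(r+s)^4}
=\frac{20s^2\big[(r+s)^2-2s(r+s)+s^2\big]}{(r+s)^6}=\frac{20\,r^2s^2}{(r+s)^6}.
$$
The last expression is symmetric in $r$ and $s$, and $1-u=r/(r+s)$, so it also equals $\Delta_x(1-u)^4$. Therefore
$$
\dv\big(a(u)\nabla u\big)=\tfrac14\big(\Delta_yu^4-\Delta_x(1-u)^4\big)=0
$$
outside $\Sigma:=\{x=0\}\cup\{y=0\}$. This set has codimension three. A cutoff that removes its $\varepsilon$-neighbourhood can thus be chosen with gradient of size $O(\varepsilon^{1/2})$ in $L^2_{loc}$. Since $a(u)\nabla u\in L^2_{loc}$, the equation holds weakly in all of $\R^6$.

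The chain rule in $H^1_{loc}$ gives \eqref{chain} with $G=\sigma(u)\nabla u$. Testing the equation with $\eta'(u)\varphi$ gives \eqref{entropy}, with equality. Finally, $u$ is homogeneous of degree zero, continuous away from the origin and onto $[0,1]$, which proves the last assertion.
\end{proof}

Consequently, {\bf (A3)} cannot be dropped from Theorems \ref{liouville} and \ref{continuity}, and Corollary \ref{iff} and Theorem \ref{holder} are false in every dimension $n\ge6$.

\begin{thebibliography}{99}

\bibitem{Caf} L.A. Caffarelli, \textit{A Harnack inequality approach to the regularity of free boundaries. Part I}, Rev. Mat. Iberoamericana 3 (1987), 139--162.

\bibitem{CE} L.A. Caffarelli and L.C. Evans, \textit{Continuity of the temperature in the two-phase Stefan problem}, Arch. Rational Mech. Anal. 81 (1983), 199--220.

\bibitem{CF} L.A. Caffarelli and A. Friedman, \textit{Regularity of the free boundary of a gas flow in an $n$-dimensional porous medium}, Indiana Univ. Math. J. 29 (1980), 361--391.

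\bibitem{Car} J. Carrillo, \textit{Entropy solutions for nonlinear degenerate problems}, Arch. Ration. Mech. Anal. 147 (1999), 269--361.

\bibitem{CP} G.-Q. Chen and B. Perthame, \textit{Well-posedness for non-isotropic degenerate parabolic-hyperbolic equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 20 (2003), 645--668.

\bibitem{D1} E. DiBenedetto, \textit{Continuity of weak solutions to a general porous medium equation}, Indiana Univ. Math. J. 32 (1983), 83--118.

\bibitem{D2} E. DiBenedetto, \textit{Degenerate Parabolic Equations}, Springer, New York, 1993.

\bibitem{DV} E. DiBenedetto and V. Vespri, \textit{On the singular equation $\beta(u)_t=\Delta u$}, Arch. Rational Mech. Anal. 132 (1995), 247--309.

\bibitem{EKM} M. Erceg, K.H. Karlsen and D. Mitrovi\'c, \textit{On the regularity of entropy solutions to stochastic degenerate parabolic equations}, arXiv:2504.01794.

\bibitem{EM} M. Erceg and D. Mitrovi\'c, \textit{Degenerate parabolic equations -- compactness and regularity of solutions}, arXiv:2309.00691.

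\bibitem{FVV} F. Feo, J.L. V\'azquez and B. Volzone, \textit{Asymptotic behaviour of solutions and free boundaries of the anisotropic slow diffusion equation}, arXiv:2412.12295.

\bibitem{Ge} B. Gess, \textit{Optimal regularity for the porous medium equation}, J. Eur. Math. Soc. 23 (2021), 425--465.

\bibitem{GH} B. Gess and M. Hofmanov\'a, \textit{Well-posedness and regularity for quasilinear degenerate parabolic-hyperbolic SPDE}, Ann. Probab. 46 (2018), 2495--2544.

\bibitem{Gi} M. Giaquinta, \textit{Growth conditions and regularity, a counterexample}, Manuscripta Math. 59 (1987), 245--248.

\bibitem{H} E. Henriques, \textit{Concerning the regularity of the anisotropic porous medium equation}, J. Math. Anal. Appl. 377 (2011), 710--731.

\bibitem{K} S.N. Kruzhkov, \textit{First order quasilinear equations in several independent variables}, Mat. Sb. 81 (1970), 228--255.

\bibitem{L} N. Liao, \textit{Regularity of weak supersolutions to elliptic and parabolic equations: lower semicontinuity and pointwise behavior}, J. Math. Pures Appl. 147 (2021), 179--204.

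\bibitem{LPT} P.-L. Lions, B. Perthame and E. Tadmor, \textit{A kinetic formulation of multidimensional scalar conservation laws and related equations}, J. Amer. Math. Soc. 7 (1994), 169--191.

\bibitem{M} P. Marcellini, \textit{Un exemple de solution discontinue d'un probl\`eme variationnel dans le cas scalaire}, Preprint 11, Istituto Matematico ``U. Dini'', Firenze, 1987.

\bibitem{P} E.Yu. Panov, \textit{On some properties of entropy solutions of degenerate non-linear anisotropic parabolic equations}, arXiv:2004.07830.

\bibitem{Sa} P.E. Sacks, \textit{Continuity of solutions of a singular parabolic equation}, Nonlinear Anal. 7 (1983), 387--409.

\bibitem{Si} L. Silvestre, \textit{Oscillation properties of scalar conservation laws}, Comm. Pure Appl. Math. 72 (2019), 1321--1348.

\bibitem{TT} E. Tadmor and T. Tao, \textit{Velocity averaging, kinetic formulations, and regularizing effects in quasi-linear PDEs}, Comm. Pure Appl. Math. 60 (2007), 1488--1521.

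\bibitem{Z} W.P. Ziemer, \textit{Interior and boundary continuity of weak solutions of degenerate parabolic equations}, Trans. Amer. Math. Soc. 271 (1982), 733--748.

\end{thebibliography}

\end{document}
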